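\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[OT2,T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}\newcommand{\cA}{\mathcal A}\newcommand{\cQ}{\mathcal Q}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}\newcommand{\fw}{\mathfrak w}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\avg}{avg}\DeclareMathOperator{\rk}{rk}
\numberwithin{equation}{section}
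\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A positive proportion of elliptic curves have Tate--Shafarevich group of large odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $Y$, a positive proportion of all elliptic curves over $\Q$ have rank $0$ and a finite Tate--Shafarevich group of odd order greater than $Y$. In particular, a positive proportion are Jacobians of genus one curves of odd prime period that fail the Hasse principle. The proof rests on a $2$-adic reciprocity law for the orders of these groups under a fixed finite set of quadratic twists.
\end{abstract}

\maketitle

\section{Introduction}

The first counterexample to the Hasse principle that most students meet is Selmer's cubic $3x^3+4y^3+5z^3=0$, an element of order $3$ in the Tate--Shafarevich group of its Jacobian. Such examples should be common. Delaunay's heuristics \cite{De} predict, for each prime $p$, that $\Sha(E)[p]\neq0$ for a positive proportion of elliptic curves $E/\Q$. This is not known for any odd $p$.

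Elements of odd order are comparatively easy to find when $E$ has an \emph{isogeny}, since local conditions can then force a Selmer group to be large \cite{Cas,BKLOS}. In this way Alp\"oge, Bhargava and Shnidman \cite{ABS}, in the course of their work on monogenic cubic fields, showed that $\Sha[3]$ has rank above any given bound for a positive proportion of the curves $y^2=x^3+k$.

However, $0\%$ of elliptic curves have a rational isogeny of prime degree. Bhargava \cite{Bh} proved that a positive proportion of plane cubics fail the Hasse principle, but this leaves open the possibility that their Jacobians form a set of density zero. As far as we know, it has not been shown that a positive proportion of elliptic curves have \emph{any} nontrivial element of odd order in $\Sha$. The purpose of this paper is to prove this, in the following stronger form.

\begin{theorem}\label{main}
Fix $Y\geq1$. When all elliptic curves over $\Q$ are ordered by height, a positive proportion have rank $0$ and a finite Tate--Shafarevich group whose order is odd and greater than $Y$.
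\end{theorem}

\noindent
Here the height of $y^2=x^3+ax+b$, with $a,b\in\Z$ minimal, is $\max\{4|a|^3,27b^2\}$, and ``positive proportion'' means positive lower density. In terms of genus one curves, we obtain the following.

\begin{theorem}\label{hasse}
A positive proportion of elliptic curves over $\Q$ are Jacobians of a genus one curve that fails the Hasse principle and whose period is a prime congruent to $\pm3\pmod 8$.
\end{theorem}

We do not construct these genus one curves. We detect them by determining $\#\Sha$ modulo a power of $2$. Write $E^d$ for the quadratic twist of $E$ by $d$, and recall that $\#\Sha$ is a square when it is finite.

\begin{theorem}\label{residues}
Fix $m\geq3$. There are a prime $p_0$ and a finite set $\mathcal D$ of squarefree integers such that a positive proportion of elliptic curves $E$ have the following property. For every odd $a$, there is a $d\in\mathcal D$ such that $E^d$ and $E^{-p_0d}$ have rank $0$ and finite Tate--Shafarevich groups, and
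\[
\sqrt{\#\Sha(E^d)\cdot\#\Sha(E^{-p_0d})}\equiv\pm a\pmod{2^m}.
\]
\end{theorem}

These theorems fall short of Delaunay's prediction, because the odd prime is allowed to depend on the curve. Nor do they show that infinitely many primes divide the order of some $\Sha(E)$, which remains open \cite{BC}. They assume no conjecture, but they use the known $p$-parts of the Birch--Swinnerton-Dyer formula in rank $0$ for odd $p$ (Theorem~\ref{bsd}); for supersingular $p$ our reference is the preprint \cite{BSTW}.

Much more is known for the twists of one \emph{fixed} curve, for instance Smith's distribution of $2^\infty$-Selmer groups \cite{Sm} and, under the generalized Riemann hypothesis, lower bounds for central values \cite{RS}. In such results the twisting parameter is large in terms of the curve. To reach a positive proportion of all curves we must keep it bounded while the curve varies, and this is the point of Theorem~\ref{residues}.

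\subsection*{Methods}
Let $K=\Q(\sqrt{-p_0})$. By Gross's formula, $L(E^d,1)L(E^{-p_0d},1)$ is essentially the square of an integer, a period of a function $\varphi$ on the class set of a definite quaternion order. Theorem~\ref{residues} will follow once we show that:
\begin{itemize}
\item[(a)] for a positive proportion of $E$, these periods, suitably normalized, are odd; and
\item[(b)] when they are odd, they are equidistributed modulo $2^m$, up to sign, as $d$ runs over a set that does not depend on $E$.
\end{itemize}

For (a), we take $E$ of squarefree discriminant $-N$ and put $F=\Q(\sqrt{-N})$. This field appears twice: $E[2]$ is induced from $F$, and the fixed points of the Atkin--Lehner involution $w$ have complex multiplication by $F$. Modulo $2$, the period is the value of $\varphi$ at one fixed point. If $\Sel_2(E)=0$, then all the relevant deformations of $E[2]$ in characteristic $2$ are dihedral, and this forces that value to be odd. Since we have no control of root numbers in our family, we must also treat the case $\#\Sel_2(E)=2$, which we do with one auxiliary prime.

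For (b), we assemble the periods into an element $\theta$ of the group ring of a ring class group, as in \cite{BD}. We choose the conductor so that every class of order $2$ is a square. The functional equation then makes $\theta$ congruent, modulo $2$ and modulo squares, to a single group element. Consequently the high multiplicative derivatives of the period with respect to $d$ agree with those of a product of Euler factors, and these are governed by Legendre symbols that we are free to choose.

Several ingredients have precedents. Calegari and Emerton \cite{CE} studied Atkin--Lehner involutions and dihedral deformations modulo $2$ (see also \cite{KM}), and Dummigan \cite{Dum} related $\Sel_2(E)$ to deformations of $E[2]$. Restricting an eigenform modulo $2$ to the fixed points of an involution is an instance of the Smith theory of Treumann and Venkatesh \cite{TV}. Twists by primes with $a_\ell$ odd are used in \cite{MRu,KL}, and relations among cubes of twists in \cite{Sm}. The mere nonvanishing in (a) follows from the $2$-converse theorem of \cite{OAI}, and the parity is what the $2$-part of the Birch--Swinnerton-Dyer formula predicts. Our proof of (a) is direct and uses neither.

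\smallskip
This paper is organized as follows. In \S\ref{sec:odd} we define admissible curves and prove that their periods are odd. In \S\ref{sec:sha} and \S\ref{sec:rec} we relate the periods to $\Sha$ and prove (b). In \S\ref{sec:count} we count admissible curves, and in \S\ref{sec:final} we deduce Theorems~\ref{main}, \ref{hasse} and~\ref{residues}.

\section{The period of an admissible elliptic curve is odd}\label{sec:odd}

\subsection{Admissible curves}\label{sec:setup}
Fix $m\geq3$ and $r\geq1$. Choose a prime $p_0\equiv-1\pmod{2^m}$ such that $13$ is inert in $K=\Q(\sqrt{-p_0})$. Then $K$ has odd class number and unit group $\{\pm1\}$, and $2$ splits in $K$. By Dirichlet's theorem and quadratic reciprocity, we may choose distinct primes $\ell_1,\dots,\ell_r\equiv1\pmod{2^m}$ that split in $K$, and then primes $q_1,\dots,q_r\equiv-1\pmod{2^m}$ that are inert in $K$, such that
\begin{equation}\label{legendre}
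\Bigl(\frac{q_i}{\ell_i}\Bigr)=-1,\qquad
\Bigl(\frac{\ell_j}{\ell_i}\Bigr)=\Bigl(\frac{q_j}{\ell_i}\Bigr)=1\quad(j\neq i).
\end{equation}
Put $M=\prod_i\ell_iq_i$. Let $\cQ$ be the infinite set of primes $q\nmid M$ that are inert in $K$ and congruent to $-1\pmod{2^m}$.

Let $\cF$ be the set of elliptic curves $E/\Q$ such that:
\begin{enumerate}
\item[(i)] the minimal discriminant of $E$ is $-N$, where $N$ is a positive squarefree multiple of $2\cdot3\cdot13$;
\item[(ii)] at each prime $\ell\mid p_0M$, the curve $E$ has good reduction and $a_\ell=a_\ell(E)$ is odd;
\item[(iii)] $E[p]$ is irreducible for every prime $p$.
\end{enumerate}

\begin{definition}
Let $E\in\cF$. The pair $(E,1)$ is \emph{admissible} if $\Sel_2(E)=0$. For $q\in\cQ$, the pair $(E,q)$ is \emph{admissible} if $E$ has good ordinary reduction at $q$, the action of $\Frob_q$ on $E[2]$ has order $2$, and $\Sel_2(E)$ has order $2$ and injects into $H^1(\Q_q,E[2])$.
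\end{definition}

Until \S\ref{sec:count}, we fix an admissible pair $(E,q)$. The curve $E$ is semistable of conductor $N$. The representation $\bar\rho$ of $G_\Q$ on $E[2]$ has image $\GL_2(\F_2)\simeq S_3$, and its quadratic subfield is $F=\Q(\sqrt{-N})$. We have $\cO_F=\Z[\sqrt{-N}]$, and the primes ramified in $F$ are those dividing $N$. For $p\mid N$, the Tate curve shows that $\Q_p(E[2])=\Q_p(\sqrt{-N})$. So $\Q(E[2])/F$ is unramified, and corresponds to a character $\nu\colon\Cl(F)\to\F_4^\times$ of order $3$. For $\ell\nmid N$,
\begin{equation}\label{aell}
a_\ell\equiv\sum_{\mathrm N\fl=\ell}\nu(\fl)\pmod 2.
\end{equation}
In particular, $p_0$ splits in $F$. If $q>1$, then $q$ is inert in $F$ and $a_q$ is even. We write $h$ for the order of the Sylow $2$-subgroup of $\Cl(F)$.

\subsection{Gross points and periods}
Let $B=K\oplus K\mathbf j$ be the quaternion algebra with $\mathbf j^2=-N$ and $\mathbf jt=\bar t\,\mathbf j$ for $t\in K$. Put $\mathbf i=\sqrt{-p_0}\in K$, and identify $F$ with $\Q(\mathbf j)$. Since $p_0$ splits in $F$, the algebra $B$ is ramified exactly at $\infty$ and at the primes dividing $N$ that are inert in $K$. Let $N^-$ be the product of these primes. The order $\cO_K\oplus\cO_K\mathbf j$ has reduced discriminant $p_0N$. Enlarging it at $p_0$ gives an Eichler order $R$ of reduced discriminant $N$. Since $13\mid N^-$ splits in $\Q(\sqrt{-1})$ and in $\Q(\sqrt{-3})$, every order of $B$ has unit group $\{\pm1\}$.

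Let $\cX=B^\times\backslash\widehat B^\times/\widehat R^\times$, a finite set. For $\ell\nmid N$, the Hecke operator on functions on $\cX$ is $(T_\ell f)([g])=\sum_\gamma f([g\gamma])$. Here $\gamma R_\ell^\times$ runs over the $\ell+1$ cosets of elements of $R_\ell$ whose norm has valuation $1$. We call these cosets \emph{neighbors}; the group $R_\ell^\times$ permutes them as it permutes the lines in $\F_\ell^2$. Let $\fw\in\widehat B^\times$ equal $\mathbf j$ at the primes dividing $N$, and $1$ elsewhere. Then $w[g]=[g\fw]$ is an involution of $\cX$ that commutes with the $T_\ell$. As all unit groups are $\{\pm1\}$, these operators are self-adjoint for the pairing $\sum_xf(x)f'(x)$.

By modularity and the Jacquet--Langlands correspondence, there is a function $\varphi\colon\cX\to\Z$, not identically even, with $T_\ell\varphi=a_\ell\varphi$ for all $\ell\nmid N$ and with $w\varphi=\pm\varphi$.

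Let $\ell\nmid p_0N$. The neighbors stable under $\cO_K$ come from the ideals of $\cO_K$ of norm $\ell$. The others are permuted simply transitively by $(\cO_K/\ell)^\times/\F_\ell^\times$; let $g_\ell$ represent one of them. For squarefree $n$ prime to $p_0N$, let $\Gamma_n$ be the ring class group of $K$ of conductor $n$, viewed as a quotient of $\widehat K^\times$. Put $g_n=\prod_{\ell\mid n}g_\ell$ and $x_n(t)=[tg_n]\in\cX$ for $t\in\Gamma_n$. The description of the neighbors gives, for $\ell\nmid p_0Nn$ and any function $f$,
\begin{equation}\label{norm}
\sum_{t'\in\Gamma_{n\ell},\ t'\mapsto t}f(x_{n\ell}(t'))=(T_\ell f)(x_n(t))-\sum_{\mathrm N\fl=\ell}f(x_n(\fl t)).
\end{equation}
For $\ell\mid n$, the unit $\mathbf j\in R_\ell^\times$ normalizes $\cO_K$, so it permutes the neighbors that are not $\cO_K$-stable. Hence $\mathbf jg_n\in\sigma_ng_n\fw\widehat R^\times$ for some $\sigma_n\in\prod_{\ell\mid n}\cO_{K,\ell}^\times$. Since $[tg_n]=[\mathbf jtg_n]=[\bar t\,\mathbf jg_n]$, we get
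\begin{equation}\label{sym}
w\,x_n(t)=x_n(\sigma_nt^{-1}),\qquad\sigma_1=1.
\end{equation}
As $\Gamma_1$ has odd order, it follows that every $w$-invariant $f\colon\cX\to\F_2$ satisfies
\begin{equation}\label{onepoint}
\sum_{t\in\Gamma_1}f(x_1(t))=f([1]).
\end{equation}

Put $n^*=\pm n\equiv1\pmod4$, and let $\chi_n(\fa)=\bigl(\frac{n^*}{\mathrm N\fa}\bigr)$. This is a primitive character of $\Gamma_n$. Gross's formula \cite{Gr}, in the form given in \cite[Thm.~1.2]{CST}, states that
\begin{equation}\label{gross}
L(E^{n^*},1)\,L(E^{-p_0n^*},1)=\frac{C}{n}\Bigl(\sum_{t\in\Gamma_n}\chi_n(t)\varphi(x_n(t))\Bigr)^2,
\end{equation}
where $C>0$ does not depend on $n$. We shall not need the value of $C$.

Let $\delta=1$ if $q=1$, and $\delta=2$ otherwise. For $c\mid M$, define the \emph{period}
\[
P(c)=\frac1\delta\sum_{t\in\Gamma_{qc}}\chi_{qc}(t)\varphi(x_{qc}(t)).
\]
The rest of this section proves the following.

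\begin{proposition}\label{odd}
The period $P(1)$ is an odd integer.
\end{proposition}

\subsection{The Hecke algebra at $2$}
Let $\fm$ be the ideal of $\Z_2[T_\ell:\ell\nmid N]$ generated by $2$ and the $T_\ell-a_\ell$. Let $\T$ be the localization at $\fm$ of the Hecke algebra generated by these operators on weight $2$ cusp forms for $\Gamma_0(N)$. Since $N$ is squarefree, $\bar\rho$ is ramified at each odd $p\mid N$ and is not finite at $2$. So $\bar\rho$ does not arise at any proper divisor of $N$, and $\T\otimes\Q$ is a product of fields corresponding to newforms $f$ of level $N$. By \cite{Car}, there is a representation
\[
\rho\colon G_\Q\to\GL_2(\T)
\]
lifting $\bar\rho$ and unramified outside $N$, with $\tr\rho(\Frob_\ell)=T_\ell$ and with determinant the cyclotomic character $\epsilon$.

\begin{lemma}\label{local}
For each $p\mid N$, there is a basis $e_1,e_2$ of $\T^2$ in which $\rho|_{G_{\Q_p}}=\left(\begin{smallmatrix}\epsilon u_p&*\\0&u_p\end{smallmatrix}\right)$ with $u_p$ unramified. If $U_p=u_p(\Frob_p)\in\T$, then $w$ acts on $(\Z_2^{\cX})_\fm$ as $\pm\prod_{p\mid N}U_p$.
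\end{lemma}

\begin{proof}
The representation attached to each newform $f$ has this shape at $p$, with a unique stable line and with $u_p(\Frob_p)=a_p(f)$. Choose $\tau$ in the inertia group with $\bar\rho(\tau)\neq1$. Then $(\rho(\tau)-1)\T^2$ contains a vector $e_1$ that is nonzero modulo $\fm$, and $e_1$ lies in the stable line for every $f$. As $\T$ is reduced, any basis $e_1,e_2$ has the required property. On the $f$-eigenspace, $w$ acts as $\prod_{p\mid N^-}a_p(f)\prod_{p\mid N/N^-}(-a_p(f))$, which gives the last assertion.
\end{proof}

The next lemma is a standard consequence of multiplicity one. It is needed only when $q>1$.

\begin{lemma}\label{free}
The $\T$-module $(\Z_2^{\cX})_\fm$ is free of rank $1$.
\end{lemma}

\begin{proof}
For $D\mid N$ with an even number of prime factors, let $J^D$ be the Jacobian of the Shimura curve of discriminant $D$ and level $N/D$. Thus $J^1=J_0(N)$. Its $\fm$-adic Tate module is a lattice in $(\T\otimes\Q)^2$ stable under $\T[\rho(G_\Q)]=M_2(\T)$. It therefore equals $\Lambda^D\otimes_\T\T^2$ for a fractional ideal $\Lambda^D$.

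For $p\mid N$, let $\Xi_p^D$ be the character group of the toric part of the reduction of $J^D$ at $p$. The toric part of the Tate module is saturated and spans the line through $e_1$, so it is $\Lambda^De_1$. Hence $\mathrm{Hom}(\Xi_p^D,\Z_2)_\fm\simeq\Lambda^D$ for every $p\mid N$.

We use two facts from \cite[\S\S3--4]{Ri}, extended to general $D$ in \cite{Bu,RT}. First, if $p,p'$ are distinct primes dividing $N/D$, there is a Hecke-equivariant injection $\Xi_p^{Dpp'}\to\Xi_{p'}^D$ whose cokernel is the square of a character group of total level $N/p$. The cokernel vanishes at $\fm$, so all the $\Lambda^D$ are isomorphic. Second, for $p\mid N^-$, the group $\Xi_p^{N^-/p}$ is the group of degree zero divisors on $\cX$. Since $\fm$ is not Eisenstein, we obtain $(\Z_2^{\cX})_\fm\simeq\Lambda^1$.

Finally, $2$ exactly divides $N$, and $\bar\rho$ is absolutely irreducible and not modular of level $N/2$. Under these hypotheses $J_0(N)[\fm]$ has dimension $2$, by the main theorem of \cite{MRi}. (That theorem uses the full Hecke algebra, but the $U_p$ lie in $\T$ by Lemma~\ref{local}.) By Nakayama's lemma, $\Lambda^1\simeq\T$.
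\end{proof}

\subsection{Dihedral deformations and the $2$-Selmer group}
Let $A=\T/2\T$. Put $z=0$ if $q=1$, and $z=T_q\in A$ if $q>1$.

\begin{proposition}\label{dihedral}
We have $\prod_{p\mid N}U_p=1$ in $A/zA$, and $\dim_{\F_2}A/zA\leq h$.
\end{proposition}

\begin{proof}
In this proof $\rho$ has values in $\GL_2(A)$, and so has determinant $1$. Choose $g_0\in G_\Q$ such that $\omega=\rho(g_0)$ has order $3$. Then $\omega^2+\omega+1=0$, and $A^2$ is free of rank $1$ over $\mathcal C=A[\omega]\simeq A\otimes\F_4$. So $M_2(A)=\mathcal C\oplus\mathcal C'$ is $\Z/2\Z$-graded, where $\mathcal C'$ consists of the $\mathcal C$-antilinear maps. These have trace zero. The reduction $\bar{\mathcal C}'$ of $\mathcal C'$ modulo $\fm$ consists of $0$ and the three involutions in $\GL_2(\F_2)$. Sending an involution to its nonzero fixed vector identifies $\bar{\mathcal C}'$, under conjugation, with $E[2]$.

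Write $\rho(g)=\alpha(g)+\beta(g)$, where $(\alpha(g),\beta(g))$ lies in $\mathcal C\times\mathcal C'$ if $g\in G_F$, and in $\mathcal C'\times\mathcal C$ otherwise. Let $I\subset\fm A$ be the ideal generated by the entries of all the $\beta(g)$. We first show that $I=zA$.

For a linear form $\mu\colon I/\fm I\to\F_2$, put $c_\mu(g)=\mu(\beta(g))\,\bar\rho(g)^{-1}\in\bar{\mathcal C}'$, where $\mu$ is applied to each entry. The grading gives $\beta(gg')=\beta(g)\alpha(g')+\alpha(g)\beta(g')$, so $c_\mu$ is a cocycle with values in $E[2]$. It vanishes at $g_0$, and $g_0-1$ is invertible on $E[2]$. So if $c_\mu$ is a coboundary, it is zero, and then $\mu=0$. We thus have an injection
\[
\mathrm{Hom}(I/\fm I,\F_2)\hookrightarrow H^1(\Q,E[2]).
\]
Moreover, for $g\notin G_F$ we have $\tr\rho(g)=\tr\beta(g)\in I$, and
\begin{equation}\label{trace}
\mu(\tr\rho(g))=\tr\bigl(c_\mu(g)\bar\rho(g)\bigr).
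\end{equation}
If $\tau\in\GL_2(\F_2)$ is an involution, then the linear form $x\mapsto\tr(x\tau)$ on $\bar{\mathcal C}'$ has kernel $\{0,\tau\}$. This kernel corresponds to $(\tau-1)E[2]$.

We claim that $c_\mu\in\Sel_2(E)$. It is unramified outside $N$, and $H^1(\mathbb R,E[2])=0$ because the discriminant is negative. Let $p\mid N$, so that $\bar\rho(G_{\Q_p})=\{1,\tau\}$ and $(\tau-1)E[2]\simeq\mu_2$. The Kummer image of $E(\Q_p)$ is the image of $H^1(\Q_p,\mu_2)$. For split reduction this follows from the Tate parametrization. The image is the same for nonsplit reduction because $\ord_pN$ is odd \cite[Lem.~2.10]{MRu}. So we must show that the homomorphism $g\mapsto\tr(c_\mu(g)\tau)$ vanishes on $G_{\Q_p}$. By Lemma~\ref{local}, $\tr\rho=2u_p=0$ on $G_{\Q_p}$. By \eqref{trace}, the homomorphism vanishes outside $G_F\cap G_{\Q_p}$, which has index $2$, and hence everywhere. This proves the claim.

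If $q=1$, it follows that $I=0$. If $q>1$, then $\dim I/\fm I\leq1$, and for $\mu\neq0$ the unramified class $c_\mu$ is nontrivial at $q$. This means that $c_\mu(\Frob_q)\notin(\Frob_q-1)E[2]$, so $\mu(T_q)\neq0$ by \eqref{trace}. In both cases $I=zA$.

Now work modulo $I$, so that $\rho|_{G_F}$ is a character $\psi\colon G_F\to(\mathcal C/I\mathcal C)^\times$. Let $\fp$ be the prime of $F$ above $p\mid N$, and let $g\in G_{F_\fp}$. By Lemma~\ref{local}, $\rho(g)=u_p(g)+\kappa(g)\mathbf n$, where $\mathbf n$ is a fixed nilpotent matrix that is nonzero modulo $\fm$. The matrix $\rho(g)$ commutes with $\omega$, whereas $\mathbf n$ does not commute with $\omega$ modulo $\fm$. Hence $\kappa(g)=0$. Thus $\psi$ is a character of $\Cl(F)$ with $\psi(\fp)=U_p$. Since $\prod_{p\mid N}\fp=(\sqrt{-N})$ is principal, $\prod_{p\mid N}U_p=1$.

The ring $A/I$ is generated by the traces of $\rho$, each of which is $0$ or of the form $\psi(g)+\psi(g)^{-1}$. So $\mathcal C/I\mathcal C=(A/I)\otimes\F_4$ is generated over $\F_4$ by the values of $\psi$. Its units of odd order lie in $\F_4^\times$. It is therefore a quotient of the group algebra over $\F_4$ of the Sylow $2$-subgroup of $\Cl(F)$, and has dimension at most $h$.
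\end{proof}

\subsection{The fixed points of the Atkin--Lehner involution}
Let $s=1+w$, acting on $\F_2^{\cX}$, so that $s^2=0$. Restriction to the set $\cX^w$ of fixed points identifies the Hecke module $H=\ker s/\mathrm{im}\,s$ with the space of functions $\cX^w\to\F_2$.

\begin{lemma}\label{fixed}
There is a prime $\fp_0$ of $F$ above $p_0$ such that the map $\Cl(F)\to\cX$ induced by $F\subset B$ identifies $H$ with the space of functions $\eta\colon\Cl(F)\to\F_2$ satisfying $\eta(\fa)=\eta(\fp_0\fa^{-1})$. Under this identification, $(T_\ell\eta)(\fa)=\sum_{\mathrm N\fl=\ell}\eta(\fa\fl)$ for all $\ell\nmid N$.
\end{lemma}

\begin{proof}
We have
\begin{equation}\label{optimal}
\{g\in\widehat B^\times:g^{-1}\mathbf jg\in\widehat R\}=\widehat F^\times\widehat R^\times.
\end{equation}
Indeed, $B_p^\times=\mathbf j^{\Z}R_p^\times$ for $p\mid N^-$. At the other primes, identify $\Q_p^2$ with $F\otimes\Q_p$. Every lattice stable under $\Z_p[\mathbf j]=\cO_F\otimes\Z_p$ is then a principal ideal, and for $p\mid N$ these lattices form a single chain. This gives \eqref{optimal}.

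The image of $\Cl(F)$ is fixed by $w$, since $\fw$ represents the principal ideal $(\mathbf j)$. Conversely, let $[g]\in\cX^w$. Then there is a $b\in B^\times$ with $g^{-1}bg\in\fw\widehat R^\times$. Its norm is $N$, and its trace is divisible by $N$ and at most $2\sqrt N$ in absolute value. So $b^2=-N$. By the Skolem--Noether theorem we may change $g$ so that $b=\mathbf j$, and then $[g]$ comes from $\Cl(F)$ by \eqref{optimal}.

Suppose that $a,a'\in\widehat F^\times$ and $ba\in a'\widehat R^\times$ with $b\in B^\times$. Then $b\mathbf jb^{-1}$ and $\mathbf j$ both lie in $a'\fw\widehat R^\times a'^{-1}$. They thus differ by a unit of an order, that is, by $\pm1$. So $b\in F^\times\cup F^\times\mathbf i$. By \eqref{optimal}, $\mathbf i$ lies in $\widehat F^\times\widehat R^\times$. As $\mathbf i$ is integral of norm $p_0$, it corresponds to a prime $\fp_0$ above $p_0$. Since $\mathbf ia=\bar a\,\mathbf i$, the fibers of $\Cl(F)\to\cX^w$ are the sets $\{\fa,\fp_0\fa^{-1}\}$.

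Finally, let $f\colon\cX\to\F_2$ be $w$-invariant, let $a\in\widehat F^\times$, and let $\ell\nmid N$. The component $\mathbf j_\ell$ acts on the neighbors at $\ell$ as an involution, and $[a\gamma]=[\mathbf ja\gamma]=w[a\mathbf j_\ell\gamma]$. So in the sum defining $(T_\ell f)([a])$, the neighbors that are not fixed cancel in pairs. The fixed ones come from the ideals of $\cO_F$ of norm $\ell$.
\end{proof}

\begin{lemma}\label{H}
We have $zH_\fm=0$ and $\dim H_\fm\geq h$. Every nonzero $\eta\in H$ killed by $\fm$ takes the value $1$ at the point $[1]$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{fixed}, because $q$ is inert in $F$ when $q>1$. Next consider the $\F_4$-valued functions on $\Cl(F)$ that transform under the odd part of $\Cl(F)$ by $\nu$, and those that transform by $\nu^{-1}$. These are two independent spaces of dimension $h$. Both are killed by a power of $\fm$, by \eqref{aell}, and they are interchanged by $\fa\mapsto\fp_0\fa^{-1}$. So $\dim H_\fm\geq h$.

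Let $\fm\eta=0$, so that $\eta(\fa\fl)+\eta(\fa\fl^{-1})=a_\ell\eta(\fa)$ for each split prime $\fl$ of norm $\ell$. Suppose $\eta(1)=0$. Every ideal class contains a split prime, so taking $\fa=1$ shows that $\eta$ is invariant under inversion. By Lemma~\ref{fixed}, it is then invariant under translation by $\fp_0$. Taking $\fl=\fp_0$ gives $a_{p_0}\eta=0$, and so $\eta=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{odd}}
Let $V=(\F_2^{\cX})_\fm$. The reduction $\bar\varphi$ of $\varphi$ is a nonzero element of $V$ killed by $\fm$ and by $s$. By Lemma~\ref{local} and Proposition~\ref{dihedral}, $s$ acts on $V$ as an element of $zA$.

If $\bar\varphi\notin sV$, then $\bar\varphi([1])=1$ by Lemma~\ref{H}, and $\sum_{t\in\Gamma_1}\varphi(x_1(t))$ is odd by \eqref{onepoint}. When $q=1$ we have $sV=0$, so this proves the proposition in that case.

Let $q>1$. If $\bar\varphi\notin sV$, then $L(E,1)\neq0$ by the preceding paragraph and \eqref{gross}. By Kolyvagin's theorem, $E$ has rank $0$ and finite $\Sha$. Then $\Sel_2(E)=\Sha(E)[2]$ has even dimension, which is a contradiction. So $\bar\varphi=s\xi$ for some $\xi\in V$. We claim that
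\begin{equation}\label{derived}
(T_q\xi)([1])=1.
\end{equation}

Since $s\in zA$, there are natural maps $\iota\colon V[z]\to H_\fm$ and $\pi\colon H_\fm\to V/zV$. They are transposes of one another for the pairing on $V$, so they have the same rank. On $\ker\iota=V[z]\cap sV$, define a Hecke-equivariant map
\[
\partial\colon\ker\iota\to H_\fm,\qquad\partial(sv)=\text{the class of }zv.
\]
Here $s(zv)=z(sv)=0$, and the class does not depend on the choice of $v$ because $zH_\fm=0$. The image of $\partial$ is $\ker\pi$. By Lemma~\ref{free}, Proposition~\ref{dihedral} and Lemma~\ref{H},
\[
\dim\ker\iota=\dim A/zA-\rk\iota\leq h-\rk\pi\leq\dim\ker\pi.
\]
So $\partial$ is injective. Thus $\partial\bar\varphi$ is nonzero and killed by $\fm$, and \eqref{derived} follows from Lemma~\ref{H}.

Since $q$ is inert in $F$, the element $\mathbf j$ fixes no neighbor at $q$. That is, $u\mapsto\sigma_qu^{-1}$ has no fixed point on the cyclic group $(\cO_K/q)^\times/\F_q^\times$. So $\sigma_q$ is not a square in that group, and $\chi_q(\sigma_q)=-1$. Now \eqref{norm} gives
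\[
P(1)=\sum_{t\in\Gamma_q,\ \chi_q(t)=1}\varphi(x_q(t))-\frac{a_q}2\sum_{t\in\Gamma_1}\varphi(x_1(t)).
\]
The last sum is even by \eqref{onepoint}, since $\bar\varphi=s\xi$ vanishes on $\cX^w$. Using \eqref{sym}, \eqref{norm}, \eqref{onepoint} and \eqref{derived} in turn, we conclude that
\[
P(1)\equiv\sum_{t\in\Gamma_q}\xi(x_q(t))=\sum_{t\in\Gamma_1}(T_q\xi)(x_1(t))=(T_q\xi)([1])=1\pmod2.
\]
This proves Proposition~\ref{odd}. \qed

\section{A positive proportion of elliptic curves have Tate--Shafarevich group of large odd order}

\subsection{Periods and Tate--Shafarevich groups}\label{sec:sha}
Let $t\mapsto[t]$ denote the projection $\Gamma_{qM}\to\Gamma_M$, and put
\[
\theta=\frac1\delta\sum_{t\in\Gamma_{qM}}\chi_q(t)\varphi(x_{qM}(t))\,[t].
\]
This lies in $\Z[\Gamma_M]$. Indeed, if $q>1$, then by \eqref{norm} each coefficient of $2\theta$ is congruent modulo $2$ to a multiple of $a_q$. Again by \eqref{norm}, for $c\mid M$ we have
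\begin{equation}\label{euler}
\chi_c(\theta)=\mathcal E(c)P(c),\qquad
\mathcal E(c)=\prod_{\ell_i\nmid c}\Bigl(a_{\ell_i}-2\Bigl(\frac{qc}{\ell_i}\Bigr)\Bigr)\prod_{q_i\nmid c}a_{q_i}.
\end{equation}
The integers $\chi_c(\theta)$ all have the same parity, and each $\mathcal E(c)$ is odd. By Proposition~\ref{odd}, therefore, \emph{every $\chi_c(\theta)$ and every $P(c)$ is a $2$-adic unit.}

For the odd primes we use the following theorem. Finiteness is due to Kolyvagin. The formula is \cite[Thm.~C]{Sk}, building on work of Kato and Skinner--Urban, when $p$ is ordinary or multiplicative. It is \cite[Thm.~1.5]{BSTW} when $p$ is supersingular. Conditions (i) and (iii) of \S\ref{sec:setup} supply the hypotheses of these results: $E$ is semistable, $3$ is not supersingular, and $E[p]$ is irreducible and ramified at every multiplicative prime other than $p$.

\begin{theorem}[\cite{Sk,BSTW}]\label{bsd}
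Let $E\in\cF$, and let $d\equiv1\pmod4$ be squarefree and divisible only by primes of good ordinary reduction for $E$. Suppose that $L(E^d,1)\neq0$. Then $E^d$ has rank $0$ and finite $\Sha$, and for every odd prime $p\nmid d$,
\[
\ord_p\frac{L(E^d,1)}{\Omega(E^d)}=\ord_p\Bigl(\#\Sha(E^d)\prod_\ell c_\ell(E^d)\Bigr),
\]
where $\Omega$ is the real period and the $c_\ell$ are the Tamagawa numbers.
\end{theorem}

We need no information at the primes dividing $d$, because we have chosen them all to be $\pm1\pmod{2^m}$.

\begin{proposition}\label{compare}
For each $c\mid M$, the curves $E^{(qc)^*}$ and $E^{-p_0(qc)^*}$ have rank $0$ and finite Tate--Shafarevich groups of odd order. If $S(c)$ is the square root of the product of these two orders, then
\[
S(c)/S(1)\equiv\pm P(c)/P(1)\pmod{2^m}.
\]
\end{proposition}

\begin{proof}
Let $d$ be $(qc)^*$ or $-p_0(qc)^*$. Since $P(c)\neq0$, we have $L(E^d,1)\neq0$ by \eqref{gross}. The primes $\ell\mid p_0M$ are ordinary, since $\ell\geq7$ and $a_\ell\neq0$. So Theorem~\ref{bsd} applies.

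View $\Sel_2(E)$ and $\Sel_2(E^d)$ inside $H^1(\Q,E[2])$. By \cite[Lem.~2.10]{MRu}, their local conditions agree at all places other than $q$. Indeed, the discriminant is negative and has odd valuation at each bad prime, $d\equiv1\pmod 8$ is prime to $N$, and $E(\Q_\ell)[2]=0$ for $\ell\mid p_0M$. So $\Sel_2(E^d)=0$ if $q=1$.

If $q>1$, consider the group obtained by dropping the local condition at $q$. It injects into the $2$-dimensional space $H^1(\Q_q,E[2])$ by admissibility. Its image is $1$-dimensional by Poitou--Tate duality, so it equals $\Sel_2(E)$. The local conditions at $q$ for $E$ and $E^d$ meet trivially \cite[Lem.~2.11]{MRu}, so again $\Sel_2(E^d)=0$. Hence $S(c)$ is odd.

The Tamagawa numbers of $E^d$ are $1$ at primes dividing $N$, and divide $4$ at primes dividing $d$. The minimal discriminant of $E^d$ is $-d^6N$, so $\Omega(E^d)\sqrt{|d|}$ depends only on $E$ and the sign of $d$. The product of the real periods of our two curves is thus a constant multiple of $1/c$. By \eqref{gross} and Theorem~\ref{bsd}, the rational numbers $P(c)/P(1)$ and $S(c)/S(1)$ have the same valuation at every odd prime not dividing $p_0qM$. Both are $2$-adic units. Their quotient is therefore, up to sign, a product of powers of primes congruent to $\pm1\pmod{2^m}$.
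\end{proof}

\subsection{A reciprocity law modulo powers of $2$}\label{sec:rec}
We identify the divisor $c=\prod_i\ell_i^{x_i}q_i^{y_i}$ of $M$ with the point $(x_i,y_i)_i$ of $W=(\F_2^2)^r$. For each $t\in\Gamma_M$, the function $c\mapsto\chi_c(t)$ is a character of $W$. Let $\cA$ be the ring of functions $W\to\Z_2$ spanned over $\Z_2$ by the characters. For a function $f$ on $W$ with invertible values, and $v\in W$, put $(\Delta_vf)(c)=f(c+v)/f(c)$.

\begin{lemma}\label{theta}
Let $\Theta(c)=\chi_c(\theta)$. For all $k\geq1$ and $v_1,\dots,v_k\in W$, the values of $\Delta_{v_1}\cdots\Delta_{v_k}\Theta$ are congruent to $\pm1\pmod{2^{k+1}}$.
\end{lemma}

\begin{proof}
The kernel of $\Gamma_M\to\Gamma_1$ has odd index and is a product of cyclic groups of orders $\ell_i-1$ and $q_i+1$. These orders are divisible by $4$, so every element of order $2$ in $\Gamma_M$ is a square.

By \eqref{sym}, the coefficients of $\theta$ at $t$ and at $\sigma t^{-1}$ agree up to sign, where $\sigma=[\sigma_{qM}]$. The sum of all the coefficients is odd, so $t\mapsto\sigma t^{-1}$ has a fixed point $t_0$, and $\sigma=t_0^2$. Thus $t$ and $\sigma t^{-1}$ always agree modulo squares, and each orbit of size $2$ contributes an element of $2\cA$ to $\Theta$. The fixed points differ from $t_0$ by elements of order at most $2$, hence by squares, and their coefficients have odd sum. It follows that
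\[
\Theta(c)=\chi_c(t_0)f(c)\qquad\text{with }f\in1+2\cA.
\]
Translation by $v$ multiplies each character by $\pm1$, so it acts trivially on $\cA/2\cA$. Hence, for $j\geq1$, the operator $\Delta_v$ maps the group $1+2^j\cA$ into $1+2^{j+1}\cA$. The lemma follows.
\end{proof}

\begin{proposition}\label{equi}
Let $\lambda$ be a nontrivial character of $(\Z/2^m\Z)^\times/\{\pm1\}$. Then
\[
\bigl|\avg_{c\mid M}\lambda(S(c))\bigr|\leq(1-4^{-m})^{r/2^m}.
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{compare}, we may replace $S$ by $P$. Let $2^{k+1}$ be the conductor of $\lambda$, so that $2\leq k\leq m-1$. For a function $f$ on a finite abelian group with values in the unit circle, put
\[
\mathcal U(f)=\avg_{c,v_1,\dots,v_k}(\Delta_{v_1}\cdots\Delta_{v_k}f)(c).
\]
This is the $2^k$-th power of the Gowers norm of $f$. It lies in $[0,1]$, and $|\avg f|^{2^k}\leq\mathcal U(f)$ by repeated use of the Cauchy--Schwarz inequality. By Lemma~\ref{theta} and \eqref{euler}, we have $\mathcal U(\lambda\circ P)=\mathcal U(\lambda\circ\mathcal E)$.

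By \eqref{legendre}, the function $\mathcal E$ factors as $\prod_i\mathcal E_i(x_i,y_i)$. Writing $a=a_{\ell_i}$, $b=a_{q_i}$ and $e=\bigl(\frac q{\ell_i}\bigr)$, we have
\[
\mathcal E_i(0,0)=(a-2e)b,\qquad\mathcal E_i(0,1)=a+2e,\qquad\mathcal E_i(1,0)=b,\qquad\mathcal E_i(1,1)=1.
\]
So $\mathcal U(\lambda\circ\mathcal E)=\prod_i\mathcal U(\lambda\circ\mathcal E_i)$, where each factor is computed on $\F_2^2$. Since $a$ is odd,
\[
(\Delta_{(1,0)}\Delta_{(0,1)}\mathcal E_i)(0,0)=\frac{a-2e}{a+2e}\equiv5\pmod8.
\]
As $\Delta_v\Delta_vf=(\Delta_vf)^{-2}$, applying $\Delta_{(1,0)}$ a further $k-2$ times raises this number to the power $(-2)^{k-2}$. The result is congruent to $1+2^k\pmod{2^{k+1}}$, and there $\lambda$ takes the value $-1$. Thus one of the $4^{k+1}$ terms in the average defining $\mathcal U(\lambda\circ\mathcal E_i)$ equals $-1$, and $\mathcal U(\lambda\circ\mathcal E_i)\leq1-4^{-m}$.
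\end{proof}

\noindent
The case $k=2$ of this computation, with Proposition~\ref{compare}, gives the simplest instance of the reciprocity law:
\[
S(1)\,S(\ell_iq_i)\equiv\pm3\,S(\ell_i)\,S(q_i)\pmod8.
\]
So among eight explicit twists of $E$, at least one has a nontrivial element of odd order in $\Sha$.

\subsection{A positive proportion of elliptic curves are admissible}\label{sec:count}
We now let $E$ vary. A family of elliptic curves defined by local conditions is \emph{large} if, for all sufficiently large $p$, the condition at $p$ excludes only curves whose discriminant is divisible by $p^2$. We use the following results from \cite[\S\S2--3]{BS}.

\begin{theorem}[Bhargava--Shankar \cite{BS}]\label{bs}\
\begin{itemize}
\item[$(a)$] A nonempty large family has positive density, and the average of $\#\Sel_2(E)$ over it is $3$.
\item[$(b)$] The nonzero elements of $\Sel_2(E)$ are represented by integral binary quartic forms with no rational linear factor. The invariants of these forms determine $E$, and their height is a fixed multiple of the height of $E$.
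\item[$(c)$] The number of $\GL_2(\Z)$-classes of irreducible integral binary quartic forms of height less than $X$ is asymptotic to a constant times $X^{5/6}$. Imposing finitely many invariant congruence conditions multiplies this constant by their density.
\end{itemize}
\end{theorem}

\begin{proposition}\label{count}
There is a finite set $\cQ_0\subset\cQ$ such that, for a positive proportion of all elliptic curves $E$, the pair $(E,q)$ is admissible for some $q\in\{1\}\cup\cQ_0$.
\end{proposition}

\begin{proof}
Conditions (i) and (ii) of \S\ref{sec:setup} define a large family with nonempty open local conditions, and (iii) holds for $100\%$ of elliptic curves \cite{Du}. So $\cF$ contains $(\kappa+o(1))X^{5/6}$ curves of height less than $X$, for some $\kappa>0$. By Theorem~\ref{bs}(a), the curves with $\#\Sel_2(E)\leq2$ have lower density at least $1/3$ in $\cF$.

Call a binary quartic form $f$ \emph{good at $q$} if it is irreducible modulo $q$ and the genus one curve $y^2=f$ over $\F_q$ has ordinary Jacobian. As $q\to\infty$, the density of the irreducible forms tends to $1/4$. The density of the forms with supersingular Jacobian tends to $0$, since $\F_q$ contains only $O(\sqrt q\log q)$ supersingular $j$-invariants and each accounts for a proportion $O(1/q)$ of the forms. So the good forms have density at least $1/5$ for all large $q$. Let $\cQ_0$ consist of $n$ such primes from $\cQ$.

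Let $E\in\cF$ have $\#\Sel_2(E)=2$, and let $f$ represent the nonzero class. Then $f$ is irreducible, because it has no linear factor and its cubic resolvent is irreducible. Suppose that $f$ is good at $q$. Then $E$ has good ordinary reduction at $q$. Moreover $\Frob_q$ acts on the roots of $f$ as a $4$-cycle. So it acts on $E[2]$ with order $2$, and the class of $f$ in $H^1(\Q_q,E[2])$ is nonzero. Thus $(E,q)$ is admissible.

By Theorem~\ref{bs}(b) and (c), the number of such $E$ of height less than $X$ for which $f$ is good at no $q\in\cQ_0$ is at most $(C'(4/5)^n+o(1))X^{5/6}$, with $C'$ an absolute constant. It suffices to choose $n$ with $C'(4/5)^n<\kappa/6$.
\end{proof}

\subsection{Proofs of Theorems~\ref{main}, \ref{hasse} and \ref{residues}}\label{sec:final}
Given $m\geq3$, choose $r$ so that the bound in Proposition~\ref{equi} is less than $2^{-m}$. Choose $p_0$ and $M$ as in \S\ref{sec:setup}, and $\cQ_0$ as in Proposition~\ref{count}. For every admissible pair $(E,q)$, orthogonality of characters shows that $S(c)$ takes every value in $(\Z/2^m\Z)^\times/\{\pm1\}$ as $c$ runs over the divisors of $M$. Together with Propositions~\ref{compare} and \ref{count}, this proves Theorem~\ref{residues} with
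\[
\mathcal D=\{(qc)^*:q\in\{1\}\cup\cQ_0,\ c\mid M\}.
\]

Now take $m\geq4$ such that $a=2^{m-1}-3$ exceeds $Y$. A positive integer congruent to $\pm a\pmod{2^m}$ is at least $a$. It is also congruent to $\pm3\pmod8$, so it has a prime factor congruent to $\pm3\pmod8$. Consider the two twists provided by Theorem~\ref{residues}, both of which have rank $0$ and $\Sha$ of odd order. One of them has $\#\Sha>Y$, and one of them has an element of prime order congruent to $\pm3\pmod8$ in $\Sha$. That element is a genus one curve of the kind required in Theorem~\ref{hasse}.

All these twists have parameter in the fixed finite set $\mathcal D\cup(-p_0\mathcal D)$. So twisting multiplies the height by a bounded factor, and each curve arises from boundedly many $E$. The twists so obtained therefore have positive lower density. This proves Theorems~\ref{main} and~\ref{hasse}. \qed

\begin{thebibliography}{99}\small

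\bibitem{ABS} L.~Alp\"oge, M.~Bhargava, and A.~Shnidman. A positive proportion of cubic fields are not monogenic yet have no local obstruction to being so. \emph{Math. Ann.}, 2025.

\bibitem{BD} M.~Bertolini and H.~Darmon. Heegner points on Mumford--Tate curves. \emph{Invent. Math.}, 126, 1996.

\bibitem{Bh} M.~Bhargava. A positive proportion of plane cubics fail the Hasse principle. arXiv:1402.1131.

\bibitem{BKLOS} M.~Bhargava, Z.~Klagsbrun, R.~Lemke Oliver, and A.~Shnidman. Elements of given order in Tate--Shafarevich groups of abelian varieties in quadratic twist families. \emph{Algebra Number Theory}, 15, 2021.

\bibitem{BS} M.~Bhargava and A.~Shankar. Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves. \emph{Ann. of Math.}, 181, 2015.

\bibitem{BC} M.~Biswas and B.~Creutz. Arbitrary finite subgroups of Tate--Shafarevich groups over function fields. arXiv:2612.19829.

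\bibitem{BSTW} A.~Burungale, C.~Skinner, Y.~Tian, and X.~Wan. Zeta elements for elliptic curves and applications. arXiv:2409.01350.

\bibitem{Bu} K.~Buzzard. Integral models of certain Shimura curves. \emph{Duke Math. J.}, 87, 1997.

\bibitem{CST} L.~Cai, J.~Shu, and Y.~Tian. Explicit Gross--Zagier and Waldspurger formulae. \emph{Algebra Number Theory}, 8, 2014.

\bibitem{CE} F.~Calegari and M.~Emerton. Elliptic curves of odd modular degree. \emph{Israel J. Math.}, 169, 2009.

\bibitem{Car} H.~Carayol. Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet. \emph{Contemp. Math.}, 165, 1994.

\bibitem{Cas} J.~W.~S. Cassels. Arithmetic on curves of genus 1, VI. \emph{J. Reine Angew. Math.}, 214/215, 1964.

\bibitem{De} C.~Delaunay. Heuristics on Tate--Shafarevitch groups of elliptic curves defined over $\Q$. \emph{Experiment. Math.}, 10, 2001.

\bibitem{Du} W.~Duke. Elliptic curves with no exceptional primes. \emph{C. R. Acad. Sci. Paris}, 325, 1997.

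\bibitem{Dum} N.~Dummigan. On a conjecture of Watkins. \emph{J. Th\'eor. Nombres Bordeaux}, 18, 2006.

\bibitem{Gr} B.~Gross. Heights and the special values of $L$-series. \emph{CMS Conf. Proc.}, 7, 1987.

\bibitem{KM} K.~Kedlaya and A.~Medvedovsky. Mod-2 dihedral Galois representations of prime conductor. In \emph{Proceedings of ANTS XIII}, 2019.

\bibitem{KL} D.~Kriz and C.~Li. Goldfeld's conjecture and congruences between Heegner points. \emph{Forum Math. Sigma}, 7, 2019.

\bibitem{MRi} B.~Mazur and K.~Ribet. Two-dimensional representations in the arithmetic of modular curves. \emph{Ast\'erisque}, 196--197, 1991.

\bibitem{MRu} B.~Mazur and K.~Rubin. Ranks of twists of elliptic curves and Hilbert's tenth problem. \emph{Invent. Math.}, 181, 2010.

\bibitem{OAI} OpenAI. Goldfeld's analytic density conjecture and the 2-converse for elliptic curves. Preprint, 2026.

\bibitem{RS} M.~Radziwi{\l}{\l} and K.~Soundararajan. Conditional lower bounds on the distribution of central values in families of $L$-functions. \emph{Acta Arith.}, 214, 2024.

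\bibitem{Ri} K.~Ribet. On modular representations of $\mathrm{Gal}(\overline{\Q}/\Q)$ arising from modular forms. \emph{Invent. Math.}, 100, 1990.

\bibitem{RT} K.~Ribet and S.~Takahashi. Parametrizations of elliptic curves by Shimura curves and by classical modular curves. \emph{Proc. Natl. Acad. Sci. USA}, 94, 1997.

\bibitem{Sk} C.~Skinner. Multiplicative reduction and the cyclotomic main conjecture for $\GL_2$. \emph{Pacific J. Math.}, 283, 2016.

\bibitem{Sm} A.~Smith. The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I. arXiv:2207.05674.

\bibitem{TV} D.~Treumann and A.~Venkatesh. Functoriality, Smith theory, and the Brauer homomorphism. \emph{Ann. of Math.}, 183, 2016.

\end{thebibliography}

\end{document}
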